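# Flow-Based Local Clustering in Almost-Linear Time and without Connectivity Assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

Orecchia and Zhu [OZ14] gave a local algorithm for cut improvement. From a seed set $A$, it finds a set whose conductance is within $O(1/\delta)$ of that of any target having a fraction $\delta\ge\sigma$ of its volume in $A$. With $N=\mathrm{vol}(A)/\sigma$ and output conductance $\phi$, it takes time $\widetilde O(N/\phi)$ or $\widetilde O(N^{1.5})$. We obtain the same guarantee in deterministic time $N^{1+o(1)}$, through an exact local algorithm for minimum-cost flow.

We then remove the dependence on the overlap, even for a single seed vertex. Let $B$ be any cluster of volume $k$ with $c$ boundary edges, in a sufficiently large graph. From most seeds in $B$ we find a set of conductance $O(\phi(B)/\epsilon)$ and volume $O(k\,c^{1+\epsilon})$, in time almost linear in this volume bound. Earlier local algorithms either lose a square root or assume that $B$ is well connected inside. In time $\mathrm{poly}(k)$ we also get an $O(\log k)$ approximation of volume at most $k$. Finally, we show that ratios $C$ close to $1$ require $k^{\Omega(1/(C-1))}$ queries, which matches our algorithm up to the constant in the exponent.

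## 1 Introduction

Many clustering tasks ask for a set of vertices that is weakly attached to the rest of a graph. For an undirected, unweighted graph $G=(V,E)$, the standard measure is the *conductance*

$$\phi(S)\stackrel{\rm def}{=}\frac{\partial S}{\min\{\mathrm{vol}(S),\mathrm{vol}(V-S)\}},$$

where $\partial S$ is the number of edges leaving $S$ and $\mathrm{vol}(S)$ is the sum of the degrees in $S$.

Algorithms that read the whole graph approximate the minimum conductance within $O(\log n)$ [LR99] or $O(\sqrt{\log n})$ [ARV09]. *Local* algorithms, introduced by Spielman and Teng [ST04], start from a seed and take time that depends only on the cluster being sought. Orecchia and Zhu [OZ14] showed that flow methods can be made local. Their results leave two gaps. The running time exceeds the explored volume by a polynomial factor, and a constant approximation requires either a large seed set or a well-connected cluster. This paper addresses both.

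### 1.1 Cut Improvement in Almost-Linear Time

A set $S^*$ *$\delta$-overlaps* with $A$ if $\mathrm{vol}(S^*\cap A)\ge\delta\,\mathrm{vol}(S^*)$. The `MQI` algorithm [LR04] competes with all subsets of $A$. Andersen and Lang [AL08] compete within $O(1/\delta)$ with all $\delta$-overlapping sets, using global flows. The main theorem of [OZ14] achieves this locally for all $\delta\ge\sigma$, in time $\widetilde O(N/\phi(S))$ or $\widetilde O(N^{1.5})$, where $N=\mathrm{vol}(A)/\sigma$.

Later work made the method more practical [VGM16, FLGM23]. The local flow routines of [HRW17, CMT26] still pay a factor inverse to the sparsity of the cut they seek. Almost-linear maximum flow [CKL+22] does not close the gap by itself, because the relevant subgraph is discovered only as flow is routed.

**Our Contribution.** We first remove the overhead in the running time.

**Theorem 1** (informal). *In deterministic time $(\mathrm{vol}(A)/\sigma)^{1+o(1)}$ one can find a set $S$ with $\mathrm{vol}(S)\le3\,\mathrm{vol}(A)/\sigma$ and $\phi(S)\le\frac{3}{2\delta}\phi(S^*)$, for every $S^*$ of at most half the total volume that $\delta$-overlaps with $A$ for some $\delta\ge\sigma$.*

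This is optimal up to the $o(1)$, since the output alone can have $\Omega(\mathrm{vol}(A)/\sigma)$ vertices.

Next we remove the factor $1/\delta$. Some restriction on $A$ is to be expected, because the target could be the union of $A$ and a distant cluster. It suffices to count the overlap inside a fixed part of the target.

**Theorem 2** (informal). *Let $\epsilon\in(0,1]$. Every set $B$ has a core containing more than half of its volume, with the following property. From any $A$ that shares volume $\sigma\,\mathrm{vol}(B)$ with the core, one can find a set $S$ with $\phi(S)=O(\phi(B)/\epsilon)$ and $\mathrm{vol}(S)=O(\mathrm{vol}(A)/\sigma^{2+\epsilon})$. The time is almost linear in this volume bound.*

**Techniques.** Both theorems use an exact local algorithm for minimum-cost flow. It runs the $\ell_1$ interior point method of [CKL+22], in the incremental form of [BLS23, CKL+24], on a graph that grows with the flow. The difficulty is that a larger graph needs more steps, and more steps may explore a still larger graph. We break this cycle by giving sink arcs a large extra length. This does not harm convergence, but it makes exploration expensive in the norm in which the method's total movement is bounded.

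### 1.2 $O(1)$-Approximation to Local Partitioning on Arbitrary Clusters

In local partitioning the seed is one vertex of an unknown cluster $B$ of volume $k$. Random-walk algorithms return conductance $\widetilde O(\sqrt{\phi(B)})$ [ACL06], or $O(\sqrt{\phi(B)/\epsilon})$ with volume $k^{1+\epsilon}$ [KL12, AOPT16].

The better guarantees that we know of all need extra hypotheses. Those of [ZLM13] and [OZ14, Theorem 3] require $B$ to mix quickly inside. Capacity releasing diffusion [WFH+17] assumes internal conductance and a smoothness condition. The $p$-norm flow diffusion of [FWY20] approaches a constant ratio as $p\to\infty$, given a seed set that already overlaps substantially with $B$. Orecchia and Zhu singled out an unconditional polylogarithmic ratio as an open goal for local algorithms.

**Our Results.** We obtain a constant ratio with no assumption on $B$.

**Theorem 3** (informal). *Let $\epsilon\in(0,1]$, and let $B$ be any set in a sufficiently large graph. For more than half of the seeds $v\in B$, counted by volume, one can find a set $S\ni v$ with*

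$$\phi(S)\le\frac{12}{\epsilon}\,\phi(B)\qquad\text{and}\qquad\mathrm{vol}(S)=O\big(\mathrm{vol}(B)\,(\partial B)^{1+\epsilon}\big).$$

*The algorithm is deterministic, and its time is almost linear in this volume bound.*

The loss in volume can be traded for a logarithmic ratio. Ratios of this kind were known for global algorithms [Räc08, ALLS24].

**Corollary 4.** *Given a seed $v$ and $k\le\mathrm{vol}(V)/2$, one can find in time $k^{O(1)}$ a set $S\ni v$ with the following property. For every $B$ of volume at most $k$, and more than half of the seeds in $B$ by volume, $\mathrm{vol}(S)\le k$ and $\phi(S)\le O(\log k)\,\phi(B)$.*

The formal version of Theorem 3 gives any ratio $C\in(1,2]$, from some seed of $B$, in time $k^{O(1/(C-1))}$. This form of the exponent is necessary.

**Theorem 5** (informal). *For ratios $C$ arbitrarily close to $1$, a local $C$-approximation needs $\Omega_C(k^{1/(3(C-1))})$ queries, from every seed.*

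Theorem 3 is almost linear in $k$ only when $\partial B=k^{o(1)}$. Theorem 5 rules out almost-linear time for ratios near $1$. We do not know whether a large constant ratio, or a polylogarithmic one, is possible in time $k^{1+o(1)}\mathrm{poly}(1/\phi(B))$.

**Techniques.** We inject mass at the seed, spread it as evenly over the edges as possible, and run `MQI` on the saturated vertices. The flow is a discretized $p=\infty$ version of the diffusion of [FWY20]. Its nested cuts are also a graph analogue of weak inverse mean curvature flow [HI01].

Most of the mass may leave $B$. We show that, unless one of the nested cuts splits off a piece of $B$ cheaply, enough mass stays to overfill $B$. Repeatedly splitting off such pieces shows that few seeds can fail. This last step is in the spirit of region growing [LR99] and boundary-linked decompositions [GRST21]. A similar trade-off, with constant ratio and output size $k^{2+\epsilon}$, was recently proved for bipartite density by different methods [KLLW26].

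**Roadmap.** Section 2 fixes notation. Section 3 proves Theorem 1. Section 4 proves Theorems 2 and 3 and Corollary 4. Appendix A states the flow results that we cite, and Appendix B proves Theorem 5.

## 2 Notation

The graph $G$ is simple and connected. An algorithm can read the degree or the $i$-th neighbor of a known vertex in constant time. For disjoint sets $P,P'$, let $e(P,P')$ be the number of edges between them. Let $h(S)\stackrel{\rm def}{=}\partial S/\mathrm{vol}(S)$, so that $h(S)=\phi(S)$ when $\mathrm{vol}(S)\le\mathrm{vol}(V)/2$. For a function $b$ on vertices, $b(S)=\sum_{v\in S}b(v)$.

## 3 Local Improvement Using Exact Minimum-Cost Flow

### 3.1 Localizing Minimum-Cost Flow

An *instance* is a directed multigraph with the following integer data:

- positive capacities and nonnegative costs on the arcs;
- an explicit list of supplies $b(v)\ge0$, with total $\Delta\ge1$;
- sink capacities $s(v)$, which bound the amount each vertex may absorb;
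- a penalty $p\ge1$ for each unit of supply left unrouted.

The goal is to minimize cost plus penalty. The instance is *$\tau$-local*, for $\tau>0$, if each vertex has a number $d(v)\ge1$ with $s(v)\ge\tau d(v)$, and has at most $d(v)$ out-arcs, which can be listed in time $O(d(v))$.

**Lemma 3.1** (local minimum-cost flow). *Consider a $\tau$-local instance and a number $N\ge|\mathrm{supp}\,b|+\Delta/\tau$. If the arc capacities, the costs, $p$ and $\Delta$ are at most $N^{O(1)}$, then an optimal integral solution can be found in deterministic time $N^{1+o(1)}$.*

The proof is in Section 3.3.

### 3.2 The Final Algorithm

**Theorem 1** (restated). *Let $A\ne\varnothing$ and $\sigma\in(0,1]$ satisfy $\mathrm{vol}(V-A)\ge\max\{1,3(1/\sigma-1)\}\,\mathrm{vol}(A)$. Put $N=\mathrm{vol}(A)/\sigma$, and suppose $\sigma$ is a ratio of integers of size $N^{O(1)}$. In time $N^{1+o(1)}$ one can find $S$ with $\mathrm{vol}(S)\le3N$ such that*

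$$\phi(S)\le\frac{3}{2\delta}\,\phi(S^*)$$

*for all $\delta\ge\sigma$ and all $S^*$ with $\mathrm{vol}(S^*)\le\mathrm{vol}(V)/2$ that $\delta$-overlap with $A$.*

*Proof.* We exactly minimize the objective of [AL08, OZ14]. Let $\varepsilon_\sigma=\min\{1,\frac{\sigma}{3(1-\sigma)}\}$ and

$$\nu(S)=\mathrm{vol}(S\cap A)-\varepsilon_\sigma\mathrm{vol}(S-A).$$

The hypothesis gives $\nu(V)\le0$, so $\nu(S)\le-\nu(V-S)\le\mathrm{vol}(V-S)$. Also $\nu(S)\le\mathrm{vol}(S)$. Hence $\phi(S)\le\partial S/\nu(S)$ whenever $\nu(S)>0$. Since $\varepsilon_\sigma(1-\delta)\le\delta/3$, we have $\nu(S^*)\ge\frac23\delta\,\mathrm{vol}(S^*)$. It therefore suffices to minimize $\partial S/\nu(S)$ over sets with $\nu(S)>0$.

Given $\lambda\in(0,2]$, give each edge capacity $1/\lambda$ and cost $0$ in both directions. Use supplies $(1+\varepsilon_\sigma)\deg$ on $A$, sink capacities $\varepsilon_\sigma\deg$ everywhere, and penalty $1$. After clearing denominators, Lemma 3.1 solves this instance in time $N^{1+o(1)}$.

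By max-flow min-cut, the unrouted supply equals $\max_S(\nu(S)-\partial S/\lambda)$. The maximum is attained by the set reachable from unrouted supply in the residual graph. All sinks in this set are saturated, so its volume is at most $(1+1/\varepsilon_\sigma)\mathrm{vol}(A)\le3N$, and a graph search finds it. We thus obtain a set of ratio below $\lambda$ whenever one exists.

The set $A$ has ratio at most $1$, and distinct ratios differ by at least $N^{-O(1)}$. A binary search with $O(\log N)$ steps finds a minimizer. $\square$

### 3.3 Proof of Lemma 3.1

Add a node $t$. Each vertex $v$ gets a *sink arc* $(v,t)$ of cost $0$ and capacity $s(v)$. Each supply vertex also gets an uncapacitated *penalty arc* $(v,t)$ of cost $p$.

The algorithm maintains a subgraph $H$, initially consisting of the supply vertices and their arcs to $t$. To *open* $v$ is to add its out-arcs, their heads, and the sink arcs of those heads. The unopened vertices of $H-t$ form the *frontier*. Let $\mathrm{OPT}$ and $\mathrm{OPT}(H)\ge\mathrm{OPT}$ be the optima of the whole instance and of its restriction to $H$.

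Let $U=N^{O(1)}$ bound the arc capacities, the costs, $p$ and $\Delta$. Let $m\ge N$ be a budget for the number of arcs of $H$, to be fixed in Step 4. Steps 1–3 apply for as long as the budget is respected. With $\kappa=\kappa(m)$ from Theorem A.1, set

$$\zeta=\frac1{3m^4U},\quad a=\frac1{\log_2(9m^4U^2)},\quad W=\frac m\Delta,\quad q=\frac a4,\quad\xi=\frac{\kappa q}{100},\quad\Gamma=\kappa q\xi .$$

We maintain a flow $f$ in $H$ that sends all supply to $t$. Every arc has a *lower slack* $f_e+\zeta$. Original arcs, and sink arcs of opened vertices, also have an *upper slack*, equal to capacity minus $f_e$. For a parameter $r>0$ and cost vector $c$, define

$$D=\sum_{\text{slacks }x}x^{-a},\qquad\Phi=\frac{c^\top f-\mathrm{OPT}+m^{-2}}{r}+D,\qquad L_e=W\cdot\mathbf 1[e\text{ is a sink arc}]+\sum_{\text{slacks }x\text{ of }e}x^{-1-a}.$$

The gradient $g=\nabla\Phi$ can be computed without knowing $\mathrm{OPT}$.

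> **Algorithm 1** `LocalMinCost`
>
> 1. Send all supply through the penalty arcs.
> 2. Run one phase for each $r=U^2,U^2/2,\dots$, ending with the first $r\le m^{-2}$. In a phase, read $f$, initialize the solver of Theorem A.1, and call `Step` until it returns a certificate. After each step, recompute $g_e$ and $L_e$ for the reported arcs.
> 3. Whenever the sink arc of a frontier vertex $v$ is read or reported to carry at least $s(v)/4$, open $v$ and update the solver. New arcs carry zero flow.
> 4. After the last phase, solve the instance restricted to $H$ using Theorem A.2.

**Step 1: stability.** Let $\bar f$ hold the last read or reported flow values, and let $\bar g,\bar L$ be the corresponding values in the solver. Each step adds a circulation $z$ with $\|\bar Lz\|_1\le\xi$. Thus $\bar L_e|f_e-\bar f_e|\le2\xi$ at all points along a step.

The arcs into $t$ carry $\Delta$ in total and at least $-\zeta$ each, so each carries at most $\Delta+1$. Opened vertices therefore have $s(v)\le8U$, and all slacks are at most $9U$. For a stored slack $\bar x$ of $e$, this gives $\bar L_e\ge\bar x^{-1-a}\ge1/(2\bar x)$. So the true slack is within a factor $1\pm4\xi$ of $\bar x$. In particular slacks stay positive, and

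$$|g_e-\bar g_e|\le10\xi\bar L_e,\qquad\bar L_e\le2L_e.\tag{3.1}$$

Each step therefore decreases $\Phi$ by at least $\Gamma-10\xi^2\ge\Gamma/2$.

Since $1/W\le\tau\le s(v)$, a frontier sink arc carries at most $s(v)/4+2\xi/W\le s(v)/2$. Hence $f$ respects every true upper capacity. Moreover, every slack is at least $\zeta$ when it is created, and then contributes at most $2$ to $D$.

We also have

$$c^\top f\ge\mathrm{OPT}(H)-m^{-2}.\tag{3.2}$$

To see this, take an optimal flow $f^\circ$ in $H$ and optimal dual potentials of absolute value at most $mU$. The reduced costs $c'_e$ are at most $3mU$, and $c^\top(f-f^\circ)=\sum_ec'_e(f_e-f^\circ_e)$. A term with $c'_e<0$ is nonnegative, because $f^\circ$ saturates $e$. A term with $c'_e>0$ is at least $-3mU\zeta$, because $f^\circ_e=0$. Summing proves (3.2), and so $\Phi\ge D\ge0$.

**Step 2: the end of a phase.** We claim that when the solver returns a certificate,

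$$\Phi-D\le2aD+2m.\tag{3.3}$$

Decompose an optimal solution of the whole instance into paths. Stop each path at its first frontier vertex, if it has one, and send it through that vertex's sink arc. This gives a flow $f^*$ in $H$ of cost at most $\mathrm{OPT}$. All its slacks are nonnegative, since frontier sink arcs have no upper slack. Put $z=f^*-f$.

If a slack $x$ changes by $y\ge-x$ along $z$, its contribution to $g^\top z$ is

$$-ax^{-1-a}y\le2ax^{-a}-ax^{-1-a}|y|.$$

The sum of $|z_e|$ over sink arcs is at most $3\Delta$, so the terms $W$ contribute at most $3m$ to $\|Lz\|_1$. Therefore

$$g^\top z\le\frac{\mathrm{OPT}-c^\top f}{r}+2aD+3am-a\|Lz\|_1.$$

The certificate and (3.1) give $g^\top z\ge-(q+10\xi)\|\bar Lz\|_1\ge-a\|Lz\|_1$. Combining the two bounds, and using $3a\le1$ and $m^{-2}/r\le2\le m$, proves (3.3).

**Step 3: total movement.** The initial cost contributes at most $2$ to $\Phi$, and the creation of slacks contributes at most $4m$ over the whole run. By (3.3), halving $r$ increases $\Phi$ by at most $2a\Phi+2m$.

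There are at most $1/a$ phases. So $\Phi=O(m/a)$ throughout, and all increases of $\Phi$ sum to $O(m/a)$. The number of steps is then $O(m/(a\Gamma))=m^{1+o(1)}$, and

$$\sum_{\text{steps}}\|\bar Lz\|_1=O\Big(\frac{m\xi}{a\Gamma}\Big)=O\Big(\frac{m\log^2m}{\kappa}\Big).\tag{3.4}$$

Since $D=O(m/a)$, all slacks are at least $2^{-O(\log^2m)}$. The numerical assumptions of Theorem A.1 are therefore met.

**Step 4: the budget.** Before $v$ is opened, the flow on its sink arc rises from $0$ to at least $\tau d(v)/4$. That arc always has length at least $W$. By (3.4), the vertices that have triggered an opening satisfy

$$\sum_vd(v)\le\frac4{\tau W}\cdot O\Big(\frac{m\log^2m}\kappa\Big)=O\Big(\frac{N\log^2m}{\kappa}\Big).$$

This includes any vertex whose opening would first exceed the budget. The graph $H$ has at most $2|\mathrm{supp}\,b|+2\sum_vd(v)$ arcs.

Choose $m$ to be the least power of two with $m\ge c_0N\log^2m/\kappa(m)$, for a large constant $c_0$. Then $m=N^{1+o(1)}$, and the budget is never exceeded.

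In the last phase, (3.2) and (3.3) give $\mathrm{OPT}(H)-\mathrm{OPT}\le r(2aD+2m)=O(1/m)<1$. Both optima are integers, so they are equal. The final static computation is therefore optimal for the whole instance. The total time is $m^{1+o(1)}$. $\square$

## 4 Local Partitioning Using Graded Flows

### 4.1 Graded Flows

Fix nonnegative integer supplies $b$ with total $2\le\Delta\le\mathrm{vol}(V)$. In this section a *flow* is an antisymmetric function $f(u,w)$ on the edges, such that each vertex absorbs an amount $b(u)-\sum_wf(u,w)\in[0,\deg(u)]$. A vertex is *saturated* if it absorbs $\deg(u)$. For disjoint sets, $f(P,P')$ is the net flow from $P$ to $P'$.

Let $Q=\lceil\ln(2\Delta)\rceil$. The *levels* are the numbers $2^i(1+j/Q)$ with integers $i\ge0$ and $0\le j<Q$. Consecutive levels $x'<x$ satisfy $x'/x\ge Q/(Q+1)$.

**Definition 4.1** (graded flow). *A graded flow is a flow $f$ together with a set $T_x$ for each level $x$. The sets grow as $x$ decreases, are empty for $x\ge\Delta$, and satisfy:*

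- *(G1) every edge leaving $T_x$ carries at least $x$ units outward;*
- *(G2) no vertex outside $T_x$ sends more than $x$ units along an edge;*
- *(G3) every vertex of $T_x$ is saturated.*

We write $X=T_1$. By (G3), $\mathrm{vol}(X)\le\Delta$.

**Lemma 4.2.** *A graded flow can be computed in deterministic time $\Delta^{1+o(1)}$.*

The proof is in Section 4.4.

### 4.2 Detaching Pieces of the Target

The following parameters appear only in the analysis. Fix $\epsilon>0$ and a power of two $\alpha\le1$, and put

$$\beta=\frac1{1+\epsilon},\qquad\theta=\frac\beta{1+\beta}=\frac1{2+\epsilon}.$$

For $P\subseteq B$ define

$$\ell_B(P)=e(P,V-B)+\alpha\,\mathrm{vol}(P),\qquad w(B)=\ell_B(B)=\partial B+\alpha\,\mathrm{vol}(B).$$

The function $\ell_B$ is additive. It measures how much flow $B$ can lose at $P$, through boundary edges or through absorption.

**Definition 4.3.** *A nonempty set $P\subseteq B$ is* detachable *from $B$ if $e(P,B-P)\le\beta\,\ell_B(P)$.*

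**Lemma 4.4** (growth). *Let $B\subseteq V$, and let $y$ be a power of two with $1\le\alpha y\le2\Delta$. If a graded flow satisfies*

$$\frac{b(B-T_y)}y+\alpha\,\mathrm{vol}(B\cap T_y)>2\,w(B)\,(\alpha y)^{-\theta},\tag{4.1}$$

*then $B\cap T_x$ is detachable from $B$ for some level $x$.*

The proof is in Section 4.5. Suppose no such set is detachable. Then at every level, the flow moving on inside $B$ is comparable to all that could have been lost so far. Measured in units of the current level, these quantities grow geometrically as the level falls. They cannot grow beyond $w(B)$.

**Lemma 4.5** (peeling). *Let $B_0=B$ and $B_{i+1}=B_i-P_i$, where $P_i$ is detachable from $B_i$. Then $w(B_i)\le w(B)$ for all $i$, and $\sum_iw(P_i)\le(1+2/\epsilon)\,w(B)$.*

*Proof.* Write $\ell_i=\ell_{B_i}(P_i)$ and $e_i=e(P_i,B_{i+1})\le\beta\ell_i$. Then

$$w(B_{i+1})=w(B_i)-\ell_i+e_i\le w(B_i)-(1-\beta)\ell_i,\qquad w(P_i)=\ell_i+e_i\le(1+\beta)\ell_i.$$

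Summing gives $\sum_iw(P_i)\le\frac{1+\beta}{1-\beta}w(B)=(1+2/\epsilon)\,w(B)$. $\square$

### 4.3 The Final Algorithm

> **Algorithm 2** `GradedCluster`$(b)$
>
> 1. Compute a graded flow for $b$, and let $X=T_1$.
> 2. Return a nonempty $S\subseteq X$ minimizing $h(S)$. When the input is a single seed $v$, minimize over sets containing $v$. If there is no candidate, return the seed set.

The second step is `MQI` [LR04]. Minimizing $\partial S-\lambda\,\mathrm{vol}(S)$ over $S\subseteq X$, with or without the constraint $v\in S$, is a minimum cut problem on $O(\Delta)$ edges once $V-X$ is contracted. Distinct values of $h$ differ by at least $\Delta^{-2}$, so $O(\log\Delta)$ such problems suffice. By Lemma 4.2 and Theorem A.2, the whole algorithm takes time $\Delta^{1+o(1)}$.

**Theorem 4.6.** *Let $\epsilon>0$, $\eta,\gamma\in(0,1]$ and $\varnothing\ne B\subsetneq V$. Let $\Delta$ be an integer with*

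$$\frac{16}\eta\,\mathrm{vol}(B)\,(8\,\partial B)^{1+\epsilon}\le\Delta\le\mathrm{vol}(V).$$

*Let $X(v)$ be the set $X$ computed from supply $\Delta$ at $v$. There is $B^g\subseteq B$ with $\mathrm{vol}(B^g)>(1-\gamma)\mathrm{vol}(B)$ such that every $v\in B^g$ lies in a set $P\subseteq B\cap X(v)$ with*

$$h(P)\le\psi\stackrel{\rm def}{=}\frac{(1+\eta)(1+2/\epsilon)}\gamma\,h(B).$$

*Proof.* Let $\alpha$ be the power of two in $(\eta h(B)/2,\ \eta h(B)]$. Then

$$w(B)\le(1+\eta)\partial B\le2\,\partial B,\qquad\alpha\Delta\ge(8\,\partial B)^{2+\epsilon}.$$

Call $v\in B$ *bad* if it lies in no set $P$ as in the statement. Start with $B_0=B$. While $B_i$ contains a bad vertex $v$, consider the graded flow from $v$, and let $y$ be the least power of two with $y\ge\Delta$.

Since $T_y=\varnothing$, the left side of (4.1) for $B_i$ is $\Delta/y>1/2$. Since $w(B_i)\le w(B)$, the right side is at most $4\,\partial B\,(\alpha\Delta)^{-\theta}\le1/2$. Lemma 4.4 gives a detachable set $P_i=B_i\cap T_x$. Put $B_{i+1}=B_i-P_i$.

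The set $T_x$ absorbs flow and receives none from outside, so it contains $v$. Thus $v\in P_i\subseteq B\cap X(v)$. Because $v$ is bad, $h(P_i)>\psi$.

When the process ends, the pieces $P_i$ cover all bad vertices. If there are any pieces, Lemma 4.5 gives

$$\psi\sum_i\mathrm{vol}(P_i)<\sum_iw(P_i)\le(1+2/\epsilon)(1+\eta)\,\partial B=\gamma\psi\,\mathrm{vol}(B).$$

Take $B^g$ to be the set of vertices of $B$ that are not bad. $\square$

**Theorem 3** (restated). *In the setting of Theorem 4.6, suppose $\Delta\le\mathrm{vol}(V)/2$. For each $v\in B^g$, `GradedCluster` with supply $\Delta$ at $v$ returns, in time $\Delta^{1+o(1)}$, a set $S\ni v$ with*

$$\mathrm{vol}(S)\le\Delta,\qquad\phi(S)\le\frac{(1+\eta)(1+2/\epsilon)}\gamma\,\phi(B).$$

*Proof.* The set $P$ is a candidate in the second step of the algorithm. Both $S$ and $B$ have volume at most $\Delta\le\mathrm{vol}(V)/2$, so $h$ and $\phi$ agree on them. $\square$

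The informal statement is the case $\eta=1$, $\gamma=1/2$. For a ratio $C\in(1,2]$, take $\gamma=1$ and $\eta=2/\epsilon=(C-1)/4$.

**Theorem 2** (restated). *Let $\epsilon>0$, $\gamma\in(0,1]$, and let $B\ne\varnothing$ have $\mathrm{vol}(B)\le\mathrm{vol}(V)/2$. There is a core $K\subseteq B$ with $\mathrm{vol}(K)>(1-\gamma)\mathrm{vol}(B)$ for which the following holds. Suppose that $\sigma\in(0,1]$, that $\mathrm{vol}(A\cap K)\ge\sigma\,\mathrm{vol}(B)$, and that $\mu>(8/\sigma)^{2+\epsilon}$ is a power of two with $\Delta=\mu\,\mathrm{vol}(A)\le\mathrm{vol}(V)/2$. Then `GradedCluster` with supply $\mu\deg$ on $A$ returns, in time $\Delta^{1+o(1)}$, a set $S$ with*

$$\mathrm{vol}(S)\le\Delta,\qquad\phi(S)\le\psi\stackrel{\rm def}{=}\frac{2(1+2/\epsilon)}\gamma\,\phi(B).$$

*Proof.* Let $\alpha$ be the power of two in $(\phi(B)/2,\ \phi(B)]$. Then $w(B)\le2\,\partial B<4\alpha\,\mathrm{vol}(B)$.

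Start with $B_0=B$. Suppose that some triple $(\sigma,A,\mu)$ satisfies the hypotheses with $B_i$ in place of $K$, but its set $X$ has no nonempty subset $P$ with $h(P)\le\psi$. Take $y=\mu/\alpha$.

Each $u\in A\cap B_i$ contributes $\alpha\deg(u)$ to the left side of (4.1) for $B_i$, whether or not $u\in T_y$. The left side is therefore at least $\alpha\sigma\,\mathrm{vol}(B)$. The right side is less than $8\alpha\,\mathrm{vol}(B)\mu^{-\theta}<\alpha\sigma\,\mathrm{vol}(B)$. Lemma 4.4 gives a detachable set $P_i\subseteq X$, and necessarily $h(P_i)>\psi$. Remove it from $B_i$ and continue.

Let $K$ be what remains when no such triple exists. As in the proof of Theorem 4.6, Lemma 4.5 shows that the removed volume is less than $\gamma\,\mathrm{vol}(B)$. For every triple satisfying the hypotheses, $X$ now contains a set with $h\le\psi$, so the output has $\phi(S)\le\psi$. $\square$

*Proof of Corollary 4.* Let $\Delta=1024k^3$. If $\mathrm{vol}(V)<\Delta$, which a graph search detects in time $O(\Delta)$, take $X=V$ and $P=B$. Otherwise apply Theorem 4.6 with $\epsilon=\eta=1$ and $\gamma=1/2$. In both cases, for more than half of the seeds by volume, $X$ contains a set $P\ni v$ with $\mathrm{vol}(P)\le k$ and $h(P)\le12\,\phi(B)$.

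Contract $V-X$ to a single vertex and apply Theorem A.3. For each tree and each $j\le k$, find a set $S\subseteq X$ with $v\in S$ and $\mathrm{vol}(S)=j$ that has minimum tree cut value. This is a dynamic program whose state at a tree node is the node's side of the cut and the volume chosen below it. For some tree and $j=\mathrm{vol}(P)$, the result has $\partial S\le O(\log k)\,\partial P$. Return the set of least conductance among those found. $\square$

### 4.4 Proof of Lemma 4.2

We process the levels in decreasing order, starting from the least level $x\ge\Delta$ with $T_x=\varnothing$. Since $G$ is connected and $\mathrm{vol}(V)\ge\Delta$, an acyclic flow exists, and it satisfies (G2) at this level. It need not be computed, because the first round replaces it.

Suppose the conditions hold at all levels down to $x$, and let $x'$ be the next level. Freeze the flow on all edges touching $T_x$. Regard the flow leaving $T_x$ as additional supply in $G-T_x$. The supplies in $G-T_x$ total at most $\Delta$, and each nonzero one is at least $1$.

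In $G-T_x$, reroute the supplies so as to minimize

$$\sum_e\max\{|f_e|-x',0\}\qquad\text{subject to }|f_e|\le x.\tag{4.2}$$

The old flow is feasible by (G2). Rerouting preserves all conditions at levels $x$ and above.

To solve (4.2), replace each direction of each edge by an arc of capacity $x'$ and cost $0$, together with an arc of capacity $x-x'$ and cost $1$. Use penalty $\Delta+1$. If some supply were left unrouted, feasibility would give an augmenting path on which only the last vertex is unsaturated. Such a path has at most $\Delta$ arcs, so using it would be cheaper. Hence an optimal solution routes everything. After scaling flows by $Q$, the instance is integral and $(Q/2)$-local with $d=2\deg$. Lemma 3.1 applies with $N=3\Delta$.

Call an ordered edge $(u,w)$ of $G-T_x$ *free* if $f(u,w)<x'$. Let $T_{x'}$ consist of $T_x$ and all vertices that cannot reach an unsaturated vertex along free edges. Only saturated vertices are added, so (G3) holds, and $T_{x'}$ can be found in time $O(\Delta)$.

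An edge leaving $T_{x'}$ either leaves $T_x$ or is not free. This gives (G1).

For (G2), suppose $u\notin T_{x'}$ and $f(u,w)>x'$. Then $w\notin T_x$, by (G1) at level $x$. Decompose the flow in $G-T_x$ into paths and cycles. If a cycle uses $(u,w)$, reducing it slightly lowers (4.2). Otherwise a path uses $(u,w)$. Reduce this path slightly from $u$ onward, and send the same amount from $u$ along free edges to an unsaturated vertex. The reduction strictly lowers (4.2), and a small push along free edges does not raise it. Both cases contradict optimality.

There are $O(\log^2\Delta)$ levels below $\Delta$, so the total time is $\Delta^{1+o(1)}$. $\square$

### 4.5 Proof of Lemma 4.4

Suppose that no set $P_x=B\cap T_x$ is detachable. Write $\ell=\ell_B$. For each level $x\in[1/\alpha,y]$ define

$$F_x=b(B-P_x)+f(P_x,B-P_x),\qquad\Psi_x=\frac{F_x}x+\ell(P_x).$$

By (G1), $F_x/x\ge e(P_x,B-P_x)\ge\beta\,\ell(P_x)$. The last inequality also holds when $P_x$ is empty. Hence

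$$F_x/x\ge\theta\,\Psi_x.\tag{4.3}$$

Let $Z\subseteq B-P_x$. This set absorbs at most $\mathrm{vol}(Z)\le x\alpha\,\mathrm{vol}(Z)$. By (G2), $f(Z,V-B)\le x\,e(Z,V-B)$. Flow conservation on $Z$ therefore gives

$$b(Z)+f(P_x,Z)\le x\,\ell(Z)+f(Z,\,B-P_x-Z).\tag{4.4}$$

Taking $Z=B-P_x$ yields $F_x\le x\,\ell(B-P_x)$, and so

$$\Psi_x\le w(B).\tag{4.5}$$

Now let $x'<x$ be consecutive levels in $[1/\alpha,y]$, and take $Z=P_{x'}-P_x$. By (4.4),

$$F_{x'}=F_x-b(Z)-f(P_x,Z)+f(Z,B-P_{x'})\ge F_x-x\,\ell(Z).$$

Divide by $x$, add $\ell(P_{x'})$, and apply (4.3) at level $x'$:

$$\Psi_x\le\frac{F_{x'}}x+\ell(P_{x'})=\Psi_{x'}-\Big(1-\frac{x'}x\Big)\frac{F_{x'}}{x'}\le\Psi_{x'}\exp\Big(-\theta\Big(1-\frac{x'}x\Big)\Big).$$

We have $1-\frac{x'}x\ge\frac{x'}x\ln\frac x{x'}\ge\frac Q{Q+1}\ln\frac x{x'}$. Multiplying over all consecutive levels from $y$ down to $1/\alpha$, and using (4.5), gives

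$$\Psi_y\le w(B)\,(\alpha y)^{-\theta Q/(Q+1)}\le2\,w(B)\,(\alpha y)^{-\theta}.$$

The last step holds because $\alpha y\le2\Delta\le e^Q$ and $e^\theta<2$.

On the other hand, $f(P_y,B-P_y)\ge0$ and $\ell(P_y)\ge\alpha\,\mathrm{vol}(P_y)$. So $\Psi_y$ is at least the left side of (4.1), a contradiction. $\square$

# Appendix

## A Preliminaries on Network Flow Algorithms

In the first result, a circulation may have entries of either sign, and $\|Lz\|_1=\sum_eL_e|z_e|$. We have reparametrized the solver so that $q$ is the threshold that it certifies.

**Theorem A.1** (min-ratio cycle solver; [CKL+24], Definition 3.7 and the accompanying theorem). *Consider a directed multigraph that grows to at most $m$ arcs, with a flow $f$, lengths $L_e>0$, gradients $g_e$, and parameters $q,\Gamma,\xi>0$. Assume that the lengths, the parameters, their reciprocals, and the values $|g_e|$ are at most $2^{\mathrm{polylog}\,m}$. For some $\kappa(m)=m^{-o(1)}\le1$, there is a deterministic data structure that supports inserting an arc with zero flow, changing the length and gradient of an arc, reading $f$, and an operation `Step`. This operation does one of the following:*

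- *It certifies that $g^\top z\ge-q\|Lz\|_1$ for all circulations $z$.*
- *It adds to $f$ a circulation $z$ with $g^\top z=-\Gamma$ and $\|Lz\|_1\le\Gamma/(\kappa q)$. It then reports some arcs with their current flows. These include every arc whose flow has moved by more than $\xi/L_e$ since it was last initialized, inserted or reported.*

*A sequence of $j$ steps reports at most $m^{o(1)}j\Gamma/(q\xi)$ arcs. Initialization and reading $f$ take time $m^{1+o(1)}$. The other operations take amortized time $m^{o(1)}$ each, plus $m^{o(1)}$ per reported arc.*

As in [CKL+22, CKL+24], numbers are kept to polylogarithmically many bits. The constants in Section 3.3 leave room for this rounding.

**Theorem A.2** ([BCK+23]). *An exact integral minimum-cost flow on $m$ arcs, with polynomially bounded integer data, can be computed in deterministic time $m^{1+o(1)}$.*

**Theorem A.3** ([Räc08]). *For an $n$-vertex capacitated graph, one can compute in polynomial time a distribution over polynomially many edge-weighted trees whose leaves are the vertices, with the following property. For every vertex set $S$, the minimum weight of tree edges separating $S$ from the other leaves is at least the capacity of the cut $S$ in each tree, and is at most $O(\log n)$ times that capacity in expectation.*

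## B A Lower Bound for Ratios Close to One

In this section vertex names and the orders of adjacency lists are random. An algorithm may be randomized, and it may query and output only vertices that it has seen.

**Theorem 5** (restated). *Let $\Lambda\ge2$ be an integer and $C=1+\frac2{3(\Lambda-1)}$. There are connected cubic graphs containing sets $B$ of arbitrarily large volume $k$ with the following property. From any seed in $B$, finding a set of conductance at most $C\phi(B)$ with probability at least $1/2$ requires $\Omega_\Lambda(k^{(\Lambda-1)/2})$ queries.*

*Proof.* For every $g$ there is a connected cubic graph of girth at least $g$ with $O(2^g)$ vertices [ES63]. Replace each of its edges by a path of length $\Lambda$, and let $B$ be the resulting vertex set. Put $M=2^{g(\Lambda-1)/2}/64$.

To each subdivision vertex attach a separate gadget. The gadget is a large connected cubic graph of girth greater than $M+1$, with one edge subdivided and the new vertex joined to $B$ by a bridge. The resulting graph is cubic, and

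$$k=O_\Lambda(2^g),\qquad\phi(B)=\frac{\Lambda-1}{3\Lambda-1},\qquad C\phi(B)=\frac13.$$

A set $S$ that induces a forest has $\partial S\ge|S|+2$, and hence $\phi(S)>1/3$. So a successful algorithm must see all vertices of some cycle. With at most $M$ queries, this cycle cannot lie in a gadget.

Let $\rho=\lfloor g\Lambda/2\rfloor-1$. The ball of radius $\rho$ around the seed in $G[B]$ induces a tree. The algorithm must therefore see a vertex of $B$ at distance $\rho$ from the seed. Until it does, its transcript has the same distribution as a run on the universal cover, which is the infinite cubic tree.

In that tree, let $\widetilde B$ be the component of the lift of $B$ that contains the seed. Since adjacency lists are randomly ordered, the position of $\widetilde B$ is uniformly random under automorphisms fixing the seed, and is independent of the transcript. Of the $3\cdot2^{\rho-1}$ vertices at distance $\rho$, at most $3\cdot2^{\lceil\rho/\Lambda\rceil}$ lie in $\widetilde B$. By a union bound, $M$ queries reach one of them with probability at most

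$$M\,2^{\lceil\rho/\Lambda\rceil+1-\rho}\le16M\,2^{-g(\Lambda-1)/2}=\frac14.$$

Thus more than $M=\Omega_\Lambda(k^{(\Lambda-1)/2})$ queries are needed. $\square$

## References

- [ACL06] R. Andersen, F. Chung, K. Lang. Local graph partitioning using PageRank vectors. FOCS 2006.
- [AL08] R. Andersen, K. Lang. An algorithm for improving graph partitions. SODA 2008.
- [ALLS24] A. Anand, E. Lee, J. Li, T. Saranurak. Approximating small sparse cuts. arXiv:2403.08983.
- [AOPT16] R. Andersen, S. Oveis Gharan, Y. Peres, L. Trevisan. Almost optimal local graph clustering using evolving sets. JACM, 2016.
- [ARV09] S. Arora, S. Rao, U. Vazirani. Expander flows, geometric embeddings and graph partitioning. JACM, 2009.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. arXiv:2309.16629.
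- [BLS23] J. van den Brand, Y. P. Liu, A. Sidford. Dynamic maxflow via dynamic interior point methods. arXiv:2212.06315.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. arXiv:2203.00671.
- [CKL+24] L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. STOC 2024. arXiv:2311.18295.
- [CMT26] J. Chuzhoy, R. Mosenzon, O. Trabelsi. Faster algorithms for global minimum vertex-cut in directed graphs. arXiv:2512.24355.
- [ES63] P. Erdős, H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. Wiss. Z. Univ. Halle, 1963.
- [FLGM23] K. Fountoulakis, M. Liu, D. Gleich, M. Mahoney. Flow-based algorithms for improving clusters. SIAM Review, 2023.
- [FWY20] K. Fountoulakis, D. Wang, S. Yang. $p$-Norm flow diffusion for local graph clustering. arXiv:2005.09810.
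- [GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
- [HI01] G. Huisken, T. Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. J. Differential Geom., 2001.
- [HRW17] M. Henzinger, S. Rao, D. Wang. Local flow partitioning for faster edge connectivity. SODA 2017.
- [KL12] T. C. Kwok, L. C. Lau. Finding small sparse cuts locally by random walk. arXiv:1204.4666.
- [KLLW26] M. Kapralov, J. Łącki, S. Lattanzi, G. Weissenberg. Constant-factor local approximation for bipartite densest subgraph. arXiv:2610.24114.
- [LR99] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. JACM, 1999.
- [LR04] K. Lang, S. Rao. A flow-based method for improving the expansion or conductance of graph cuts. IPCO 2004.
- [OZ14] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014. arXiv:1307.2855.
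- [Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [ST04] D. Spielman, S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
- [VGM16] N. Veldt, D. Gleich, M. Mahoney. A simple and strongly-local flow-based method for cut improvement. arXiv:1605.08490.
- [WFH+17] D. Wang, K. Fountoulakis, M. Henzinger, M. Mahoney, S. Rao. Capacity releasing diffusion for speed and locality. arXiv:1706.05826.
- [ZLM13] Z. A. Zhu, S. Lattanzi, V. Mirrokni. A local algorithm for finding well-connected clusters. ICML 2013.
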